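\documentclass[a4paper,12pt,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[marginratio=1:1,height=597pt,width=455pt,tmargin=117pt]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\Fp}{\overline{\mathbb{F}}_{p}}
\newcommand{\Fq}{\mathbb{F}_{q}}
\newcommand{\Qp}{\mathbb{Q}_{p}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Pas}{Pa\v{s}k\={u}nas}
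\title[The number of supersingular representations]{On the number of irreducible supersingular representations of $\mathrm{GL}_{2}(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $F\neq\Qp$ be a non-archimedean local field of residual characteristic $p$. We prove that every universal supersingular module of $\mathrm{GL}_{2}(F)$ has exactly $2^{\aleph_{0}}$ irreducible admissible quotients up to isomorphism, with no restriction on $p$ or on the weight. More precisely, any finite part of an irreducible admissible supersingular representation is shared by a family of such representations with infinitely many free parameters. Some members of this family are not defined over any finite field.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a non-archimedean local field with residue field $\Fq$, where $q=p^{f}$. Barthel and Livn\'e \cite{bl94} reduced the classification of the irreducible admissible $\Fp$-representations of $G=\mathrm{GL}_{2}(F)$ to the supersingular case. The supersingular representations are the irreducible quotients of the \emph{universal supersingular modules} $\pi(\sigma,0,\eta)$, which are attached to a weight $\sigma$ and a character $\eta$ of $F^{\times}$. For $F=\Qp$ these modules are themselves irreducible and admissible \cite{bre03}. For other fields, the local constructions rely on the diagrams of \Pas\ \cite{pas04}. One prescribes a finite part of the actions of a vertex stabilizer and an edge stabilizer of the tree, and then completes both actions inside an injective hull.

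Breuil and \Pas\ \cite{bp12} obtained infinite families in this way for unramified $F\neq\Qp$, and Hu \cite{hu10} found that their diagrams need not determine the representation. Schein \cite{sch23} treated some ramified fields with $f=2$. Sheth \cite{she22} proved that $\pi(\sigma,0,\eta)$ has infinitely many irreducible admissible quotients if $p>3$, $f>1$, and the digits $r_{j}$ of $\sigma$ satisfy $1\leq r_{j}\leq p-3$. The families written down in these papers are indexed by finitely many scalars, so they are countable. When $f=1$, diagrams of level one do not distinguish $F$ from $\Qp$. Le and Singh \cite{ls26} (for $p\geq7$) and Huang \cite{hua26} (for $p\geq5$ and $F/\Qp$ totally ramified) recently got around this with explicit diagrams of level two, which they use to construct non-admissible irreducible representations.

Here we determine the number of irreducible admissible quotients of $\pi(\sigma,0,\eta)$ in all cases. It is $2^{\aleph_{0}}$ for every $F\neq\Qp$, every $p$ and every $\sigma$ (Corollary \ref{count}). This follows from a more precise result, Theorem \ref{main}. Take finitely many irreducible admissible supersingular representations with a common central character, and truncate their direct sum at any finite level. Then the resulting diagram is contained in each member of a family $(\pi_{\lambda})$ of pairwise non-isomorphic irreducible admissible supersingular representations, all with the same socle, indexed by the \emph{sequences} $\lambda=(\lambda_{1},\lambda_{2},\ldots)$ in $\Fp$. Thus no such representation is singled out by a finite part of its diagram. Moreover, continuum many of the $\pi_{\lambda}$ are defined over one finite field, and continuum many are defined over no finite field. We know of no earlier construction of uncountably many irreducible admissible $\Fp$-representations of $G$, or of one that does not descend to a finite field.

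The proof has two inputs. The first is the theorem of Hu \cite{hu12}, Schraen \cite{schr15} and Wu \cite{wu21} that supersingular representations are not finitely presented when $F\neq\Qp$. We show that a new relation can be given an arbitrary value, provided the injective hull contains a target of the right type. For this we conjugate one of the two actions by an automorphism commuting with the Iwahori subgroup, a device related to those in \cite{bp12,hu10,hua26}. The type of the relations is out of our control. The second input removes this difficulty: any two types are joined by a chain of explicit relations (Theorem \ref{connected}). These chains are suggested by the cyclic modules of \cite{she22}. The vectors that produce them are close to the invariants computed by Schein \cite{sch14} and Hendel \cite{hen19}. We only ask for invariance under a unipotent subgroup, and this is why no genericity hypothesis is needed.

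Finally, iterating the construction shows that every universal supersingular module has a non-admissible irreducible quotient when $F\neq\Qp$ (Corollary \ref{nonadm}). Such representations were constructed in \cite{le19,gs20,gls23,ls26,hua26} under restrictions on $p$ and on the weight.

\medskip
\noindent\textbf{Notation and convention}: The prime $p$ is arbitrary. Let $\OO$ be the valuation ring of $F$, let $\varpi$ be a uniformizer, and let $[\lambda]$ be the Teichm\"uller lift of $\lambda\in\Fq\subset\Fp$. Put
\[
u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right),\qquad
\beta=\left(\begin{smallmatrix}\varpi&0\\0&1\end{smallmatrix}\right),\qquad
s=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right),\qquad
\Pi=\left(\begin{smallmatrix}0&1\\\varpi&0\end{smallmatrix}\right),
\]
and $U_{j}=u(\varpi^{j}\OO)$ for $j\in\mathbb{Z}$. We write $Z$ for the center of $G$, $K$ for $\mathrm{GL}_{2}(\OO)$, $K(n)$ for its $n$-th principal congruence subgroup, $I$ for the upper triangular Iwahori subgroup, $I(1)$ for the pro-$p$ radical of $I$, and $N$ for the group generated by $I$ and $\Pi$. Then $G$ is the amalgam of $KZ$ and $N$ over $IZ$ \cite[II.1.4]{ser03}. Let $H$ be the group of matrices $\diag([a],[d])$, and let $\alpha$ be its character $a/d$. Characters $\chi$ of $H$ are also viewed as characters of $I$, and $\chi^{s}$ denotes the conjugate of $\chi$ by $s$.

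Fix a smooth character $\zeta$ of $Z$ with $\zeta(\varpi)=1$; an unramified twist reduces any central character to this case. \emph{All representations of groups containing $Z$ are smooth with central character $\zeta$}, and injectivity refers to this category. Coefficients are in $\Fp$ unless another field is named. We consider only characters of $H$ that agree with $\zeta$ on $H\cap Z$. They form a single orbit under multiplication by $\alpha$.

A \emph{weight} is an irreducible representation of $KZ$. It has the form $\bigotimes_{j=0}^{f-1}(\mathrm{Sym}^{r_{j}})^{\mathrm{Frob}^{j}}\otimes\det^{m}$ with $0\leq r_{j}\leq p-1$. Put $r=\sum r_{j}p^{j}$, and write $b\preceq r$ if each $p$-adic digit of $b$ is at most the corresponding digit of $r$. The weight $\sigma$ has the monomial basis $X^{r-b}Y^{b}$, $b\preceq r$, with $u([\lambda])Y^{r}=(\lambda X+Y)^{r}$. The vector $X^{r}$ spans $\sigma^{I(1)}=\sigma^{U_{0}}$. Each $\chi$ is the character on this line for a unique weight $\sigma_{\chi}$ with $1\leq r\leq q-1$. We denote this $r$ by $r(\chi)$; it satisfies $r(\chi\alpha^{-1})\equiv r(\chi)-2$ modulo $q-1$. The remaining weights are one-dimensional. If $\chi=\chi^{s}$, then $\Ind_{I}^{K}\chi$ is the direct sum of $\sigma_{\chi}$ and a one-dimensional weight. Let $\sigma^{[s]}$ be the weight with digits $p-1-r_{j}$ and twist $\det^{m+r}$. It is not isomorphic to $\sigma$, and the characters on $\sigma^{I(1)}$ and $(\sigma^{[s]})^{I(1)}$ are conjugate by $s$.

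We regard $\sigma$ as a subspace of the compact induction $\ind_{KZ}^{G}\sigma$. The Hecke operator $T$ is the $G$-endomorphism given by
\begin{equation}\label{T}
T(X^{r-b}Y^{b})=\sum_{\lambda\in\Fq}(-\lambda)^{b}\,u([\lambda])\beta X^{r}+\delta_{b,r}\,\beta^{-1}Y^{r},
\end{equation}
where $0^{0}=1$. It acts on $\Hom_{K}(\sigma,\pi)=\Hom_{G}(\ind_{KZ}^{G}\sigma,\pi)$ for every $\pi$. We put $\pi(\sigma,0,1)=\ind_{KZ}^{G}\sigma/(T)$, and $\pi(\sigma,0,\eta)$ is its twist by $\eta\circ\det$. An irreducible admissible $\pi$ is supersingular if and only if $T$ is nilpotent on every $\Hom_{K}(\sigma,\pi)$. These facts can be found in \cite{bl94}, \cite[\S2]{bre03} and \cite[\S2]{bp12}.

\section{Linked characters}

Put $h=\sum_{\lambda\in\Fq}u([\lambda])\beta\in\Fp[G]$. This element commutes with $H$, and it preserves $V^{U_{0}}$ for every representation $V$ of $G$. It also preserves the invariants under $C=U_{0}K(n)$ for $n\geq1$, because $C\beta C=\bigsqcup_{\lambda}u([\lambda])\beta C$.

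\begin{definition}
Let $\XX(V)$ be the set of characters $\chi$ for which there is a $\chi$-eigenvector $x\in V^{U_{0}}$ such that $x,hx,h^{2}x,\ldots$ are linearly independent. We say that $\chi$ is \emph{linked} to $\chi'$, and write $\chi\to\chi'$, if $\chi'\in\XX(\pi(\sigma_{\chi},0,1))$. An irreducible representation $\rho$ of $KZ$ or of $N$ has \emph{type} $\chi$ if $\chi$ occurs in $\rho^{I(1)}$.
\end{definition}

\begin{lemma}\label{X}
\begin{enumerate}
\item If $V'\subseteq V$, then $\XX(V)\subseteq\XX(V')\cup\XX(V/V')$.
\item If $V$ is admissible, then $\XX(V)$ is empty.
\item If $\rho$ is an irreducible representation of $KZ$ or of $N$, and $\chi\in\XX(\ind^{G}\rho)$, then $\rho$ has type $\chi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x$ be as in the definition. If the images of the $h^{n}x$ in $V/V'$ are dependent, then $P(h)x\in V'$ for some polynomial $P\neq0$, and this vector shows that $\chi\in\XX(V')$. This gives (1). All the $h^{n}x$ are fixed by one open subgroup, which gives (2).

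For (3), first let $\rho$ be any finite-dimensional representation of $KZ$. The Iwasawa decomposition gives $\ind_{KZ}^{G}\rho=\bigoplus_{j\in\mathbb{Z}}\ind_{U_{j}}^{u(F)}\beta^{j}\rho$. For large $n$, the vector $x$ lies in $\bigoplus_{j\geq-n}\Ind_{U_{j}}^{U_{-n}}\beta^{j}\rho$. The $U_{-n}$-invariants of this space are a sum of copies of the $H$-representation $\rho^{U_{0}}$. They contain the non-zero $\chi$-eigenvector
\[
\beta^{-n}h^{n}x=\sum_{u\in U_{-n}/U_{0}}ux,
\]
so $\chi$ occurs in $\rho^{U_{0}}$. This settles the case of weights. An irreducible representation $\rho$ of $N$ is trivial on $I(1)$ and embeds in $\Ind_{IZ}^{N}\chi'$, where both $\chi'$ and $\chi'^{s}$ occur in $\rho$. Hence $\ind_{N}^{G}\rho$ embeds in $\ind_{KZ}^{G}\Ind_{IZ}^{KZ}\chi'$. We conclude because $(\Ind_{IZ}^{KZ}\chi')^{U_{0}}=\chi'\oplus\chi'^{s}$.
\end{proof}

If $F\neq\Qp$, then either $p\in\varpi^{2}\OO$ (this includes characteristic $p$), or $F$ is unramified over $\Qp$ with $f>1$. We construct links in both cases.

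\begin{lemma}\label{links}
Let $r=r(\chi)=\sum r_{j}p^{j}$.
\begin{enumerate}
\item If $p\in\varpi^{2}\OO$, then $\chi\to\chi\alpha^{-1}$.
\item If $F/\Qp$ is unramified with $f>1$, then $\chi\to\chi\alpha^{-(r_{i}+1)p^{i}}$ for every $0\leq i\leq f-1$ such that $r\neq(p-1)p^{i}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $V=\ind_{KZ}^{G}\sigma_{\chi}$ and $v=X^{r}$. Since $r>0$, we have $Tv=hv$. Call a product $u([\lambda_{1}])\beta\cdots u([\lambda_{d}])\beta$ a \emph{word} of length $d$. These words send the standard vertex of the tree to distinct vertices at distance $d$. The \emph{radius} of a non-zero element of $V$ is the largest distance that occurs in its support. Let $\mathcal{P}$ be the span of the functions $\mu\mapsto\mu^{b}$ on $\Fq$ with $b\preceq r$.

By \eqref{T}, for $0\neq w\in\sigma_{\chi}$ the part of $Tw$ supported on the words of length one is $\sum_{\mu}P_{w}(\mu)u([\mu])\beta v$, with $0\neq P_{w}\in\mathcal{P}$ and $P_{v}=1$. Translating by $G$, we see that $T$ raises the radius by exactly one. In particular, $T$ is injective. We also see the following. If $y\in TV$ has radius $d+1$ and $g$ is a word of length $d$, then the part of $y$ supported on the words $gu([\mu])\beta$ is
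\begin{equation}\label{top}
g\sum_{\mu}P(\mu)u([\mu])\beta v\qquad\text{with }P\in\mathcal{P}.
\end{equation}
If moreover $y\in T^{2}V$ and $d\geq1$, then $P$ is constant. Since $TV/T^{2}V\cong V/TV$, Lemma \ref{X} (1) gives $\XX(V/T^{2}V)\subseteq\XX(V/TV)$. So we may work in either quotient.

For a function $\phi$ of $(\lambda,\mu)\in\Fq^{2}$, put
\[
x_{\phi}=\sum_{\lambda,\mu}\phi(\lambda,\mu)\,u([\lambda])\beta\,u([\mu])\beta\,v=\sum_{\lambda,\mu}\phi(\lambda,\mu)\,u([\lambda]+\varpi[\mu])\beta^{2}v.
\]
Take $\phi=\mu^{a}$ with $a>0$. Then $x_{\phi}$ is an eigenvector of $H$ with character $\chi\alpha^{-a}$. The vector $h^{n}x_{\phi}$ is the sum of the $g\sum_{\mu}\mu^{a}u([\mu])\beta v$ over all words $g$ of length $n+1$. By \eqref{top}, the vectors $h^{n}x_{\phi}$ are linearly independent modulo $T^{2}V$. They are linearly independent modulo $TV$ if $\mu^{a}\notin\mathcal{P}$. It remains to check invariance under $U_{0}$.

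Fix $y\in\OO$ with reduction $\bar y$, and define a function $c$ on $\Fq$ by
\[
[\lambda]+y\equiv[\lambda+\bar y]+\varpi[c(\lambda)]\pmod{\varpi^{2}}.
\]
As $U_{2}$ fixes $\beta^{2}v$, we have $(u(-y)-1)x_{\phi}=x_{\psi}$ with $\psi=(\mu+c(\lambda))^{a}-\mu^{a}$. In case (1), the function $c$ is constant. In case (2), the addition law of Witt vectors shows that $c(\lambda)^{p}$ is a polynomial in $\lambda$ of degree at most $p-1$.

In case (1), take $a=1$. Then $x_{\psi}=c\,h^{2}v=c\,T^{2}v$, as required.

In case (2) with $r_{i}=p-1$, take $a=p^{i+1}$. Then $\psi=c(\lambda)^{p^{i+1}}$ is a combination of monomials $\lambda^{b}$ with $b\preceq(p-1)p^{i}$. Each such $b$ satisfies $b\preceq r$ and $b\neq r$. So \eqref{T} gives
\[
x_{\lambda^{b}}=T\Big(\sum_{\lambda}\lambda^{b}u([\lambda])\beta v\Big)=\pm T^{2}(X^{r-b}Y^{b}),
\]
and $x_{\psi}\in T^{2}V$.

In case (2) with $r_{i}\leq p-2$, take $a=(r_{i}+1)p^{i}$, so that $\mu^{a}\notin\mathcal{P}$. We have
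\[
\psi=\sum_{b=0}^{r_{i}}\binom{r_{i}+1}{b}c(\lambda)^{(r_{i}+1-b)p^{i}}\mu^{bp^{i}}.
\]
By \eqref{T}, the sum $\sum_{\mu}\mu^{bp^{i}}u([\mu])\beta v$ lies in $TV$ if $bp^{i}\neq r$, and is congruent to $\pm\beta^{-1}Y^{r}$ modulo $TV$ if $bp^{i}=r$. Hence $x_{\psi}\in TV$ unless $r=r_{i}p^{i}$. In that case, $x_{\psi}$ is congruent to a multiple of
\[
\sum_{\lambda}c(\lambda)^{p^{i}}(\lambda X+Y)^{r}\in\sigma_{\chi}.
\]
Let $0\leq i'\leq f-1$ be congruent to $i-1$ modulo $f$. Then $i'\neq i$, because $f>1$. The powers of $\lambda$ in the last sum have exponents $b'p^{i'}+bp^{i}$ with $b'\leq p-1$ and $b\leq p-2$. These exponents are smaller than $q-1$, so the sum vanishes.
\end{proof}

\begin{theorem}\label{connected}
Let $F\neq\Qp$. For any two characters $\chi$ and $\chi'$, there is a chain of links $\chi\to\cdots\to\chi'$.
\end{theorem}
\begin{proof}
If $p\in\varpi^{2}\OO$, this is immediate from Lemma \ref{links} (1). Otherwise we use Lemma \ref{links} (2). As $p$ is invertible modulo $q-1$, it is enough to join each $\chi$ to $\chi\alpha^{-p}$. Let $r=r(\chi)$. If $r_{1}=0$, one link with $i=1$ suffices. If $r_{1}>0$ and $r_{0}=p-1$, one link with $i=0$ suffices.

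In the remaining case, $r=r_{0}+pt$ with $r_{0}\leq p-2$ and $t\geq1$. We have $\chi\to\chi_{1}=\chi\alpha^{-(r_{0}+1)}$, and $r(\chi_{1})$ is congruent to $r'=(p-2-r_{0})+p(t-1)$. If $r'>0$, then $r(\chi_{1})=r'$, and the link with $i=0$ leads to $\chi_{1}\alpha^{-(p-1-r_{0})}=\chi\alpha^{-p}$. If $r'=0$, then $r_{0}=p-2$ and $r(\chi_{1})=q-1$. The link with $i=f-1$ then leads to $\chi_{1}\alpha^{-q}=\chi\alpha^{-p}$.
\end{proof}

\section{Envelopes and their twists}

In this section, up to Proposition \ref{generator}, the coefficient field is any field $k$ with $\Fq\subseteq k\subseteq\Fp$. The irreducible representations of $KZ$ and of $N$ are finite in number, absolutely irreducible, and defined over $\Fq$. We use the standard properties of injective hulls (see \cite[\S6]{pas04} and \cite[\S9]{bp12}). Hulls preserve admissibility and commute with extension of scalars. Restriction to $IZ$ and induction from $IZ$ preserve injectivity. An injective representation of $IZ$ is determined by its socle, which is its space of $I(1)$-invariants.

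\begin{definition}
A representation $\pi$ of $G$ is \emph{$T$-nilpotent} if it is admissible and $T$ is nilpotent on $\Hom_{K}(\sigma,\pi)$ for every weight $\sigma$. An \emph{envelope} is a $T$-nilpotent representation whose restrictions to $KZ$ and to $N$ are injective.
\end{definition}

Subrepresentations and extensions of $T$-nilpotent representations are $T$-nilpotent.

\begin{lemma}\label{types}
Let $\pi$ be $T$-nilpotent.
\begin{enumerate}
\item If $\chi=\chi^{s}$, then the $\chi$-eigenspace $M$ of $\pi^{I(1)}$ is free over $k[\Pi]/(\Pi^{2}-1)$. If $M\neq0$, then $\pi$ contains $\sigma_{\chi}$.
\item Let $\chi$ be arbitrary, and let $\pi'\subseteq\pi$ be generated by a copy of $\sigma_{\chi}$. Then every irreducible representation of $KZ$ or of $N$ of type $\chi$ has an embedding in $\pi'$ whose image generates $\pi'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\chi=\chi^{s}$. Since $\Ind_{I}^{K}\chi$ is semisimple, we have $M=M_{0}\oplus M_{1}$, where the non-zero vectors of $M_{0}$ generate one-dimensional weights and those of $M_{1}$ generate copies of $\sigma_{\chi}$. The element $\sum_{\lambda}u([\lambda])s$ acts by $0$ on $M_{0}$ and by $-(-1)^{m}$ on $M_{1}$. Write $\Pi|_{M}=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in this decomposition. We have $\beta=s\Pi$ and $\beta^{-1}Y^{r}=(-1)^{m}\Pi X^{r}$. So \eqref{T} shows that $a$ and $d$ are, up to sign, the operators $T$ of the two weights. Hence they are nilpotent. From $\Pi^{2}=1$ we get that $bc=1-a^{2}$ and $cb=1-d^{2}$ are invertible. Thus $b:M_{1}\to M_{0}$ is bijective and $M=M_{1}\oplus\Pi M_{1}$, which proves (1).

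For (2), let $v$ span the $I(1)$-invariants of the given copy of $\sigma_{\chi}$. If $\chi\neq\chi^{s}$, the representations in question are $\sigma_{\chi}$ and the span of $v$ and $\Pi v$. If $\chi=\chi^{s}$, they are $\sigma_{\chi}$ and the lines spanned by $bv$ and by $v\pm\Pi v$. A subrepresentation containing one of these lines contains $(1-d^{2})v$ or $(1\pm d)v$. Its intersection with $M_{1}$ is stable under the nilpotent operator $d$, so it contains $v$.
\end{proof}

The next lemma is a variant of the construction in \cite[\S6]{pas04} and \cite[\S9]{bp12}. We give the proof because we need injectivity for $N$ also when $p=2$.

\begin{lemma}\label{extend}
Let $\Omega$ be an admissible injective representation of $KZ$, and let $A\subseteq\Omega$ be an $IZ$-subrepresentation whose action is extended to $N$. Suppose that, for every $\chi=\chi^{s}$, the $\chi$-eigenspace of $\Omega^{I(1)}$ lies in $A$ and is free over $k[\Pi]/(\Pi^{2}-1)$. Then the action of $IZ$ on $\Omega$ extends to an action of $N$ that makes $\Omega$ injective and restricts to the given action on $A$.
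\end{lemma}
\begin{proof}
The representation $A^{I(1)}$ of $N/I(1)$ is induced from $IZ/I(1)$, hence injective. So the $N$-injective hull $A'$ of $A$ satisfies $A'^{I(1)}=A^{I(1)}$, and $A'$ is also an $IZ$-injective hull of $A$. We may therefore write $\Omega=A'\oplus A''$ as $IZ$-representations.

The multiplicity of $\chi$ in $\Omega^{I(1)}$ is $\dim\Hom_{K}(\Ind_{I}^{K}\chi,\Omega)$. It equals that of $\chi^{s}$, because the two induced representations have the same Jordan--H\"older factors. The multiplicities of $\chi$ and $\chi^{s}$ in $A^{I(1)}$ also agree. Hence $A''^{I(1)}$ is a sum of pairs $\chi\oplus\chi^{s}$ with $\chi\neq\chi^{s}$. It follows that $A''$ is the restriction of $\Ind_{IZ}^{N}E$ for an injective representation $E$ of $IZ$.
\end{proof}

\begin{corollary}\label{envelopes}
\begin{enumerate}
\item Every $T$-nilpotent representation $\pi$ embeds in an envelope with the same $K$-socle.
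\item \textup{(cf.\ \cite{pas04})} For every weight $\sigma$, there is an envelope $\Omega_{\sigma}$ with $K$-socle $\sigma\oplus\sigma^{[s]}$ in which $\Pi$ exchanges $\sigma^{I(1)}$ and $(\sigma^{[s]})^{I(1)}$. The subrepresentation $\pi_{\sigma}$ generated by $\sigma$ is an irreducible quotient of $\pi(\sigma,0,1)$.
\end{enumerate}
\end{corollary}
\begin{proof}
For $\chi=\chi^{s}$, the $\chi$-eigenvectors in $\Omega^{I(1)}$ lie in the $K$-socle of $\Omega$. For (1), apply Lemmas \ref{types} (1) and \ref{extend} to the $KZ$-injective hull of $\pi$, with $A=\pi$. The two actions glue to an action of $G$, and the spaces $\Hom_{K}(\sigma,-)$ are unchanged.

For (2), apply Lemma \ref{extend} to the hull of $\sigma\oplus\sigma^{[s]}$, with $A=(\sigma\oplus\sigma^{[s]})^{I(1)}$ and $\Pi$ exchanging the two lines. By \eqref{T}, the operator $T$ sends the inclusion of $\sigma$ to a map $\sigma\to\sigma^{[s]}$, which is zero. The same holds with the two weights exchanged. A non-zero subrepresentation contains one of the two weights, hence both, and so it contains $\pi_{\sigma}$.
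\end{proof}

\begin{definition}
Let $\Omega$ be a $T$-nilpotent representation. A \emph{twist} of $\Omega$ is an action of $G$ on the same vector space with the same restriction to $IZ$. Two twists \emph{agree to level} $\ell\geq1$ if every element of $KZ\cup N$ acts in the same way on $\Omega^{K(\ell)}$ in both.
\end{definition}

We use three properties of twists without further comment.
\begin{itemize}
\item A twist that agrees with $\Omega$ to level one has the same $K$-socle and is $T$-nilpotent, by \eqref{T}.
\item An identity $gx=y$, with $g\in k[G]$ and $x,y\in\Omega$, remains true in every twist that agrees with $\Omega$ to a sufficiently high level. To see this, write the group elements as products of elements of $KZ\cup N$. Only finitely many intermediate vectors occur.
\item Let $\Omega_{0},\Omega_{1},\ldots$ be twists such that $\Omega_{m+1}$ agrees with $\Omega_{m}$ to level $\ell_{m}$, where $\ell_{0}<\ell_{1}<\cdots$. Then each $gx$ is eventually constant. This defines a \emph{limit} twist, which agrees with $\Omega_{m}$ to level $\ell_{m}$.
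\end{itemize}

We now list the relations of a cyclic representation one step at a time. Let $\sigma$ be a weight in a representation $\Omega$ of $G$, and let $S$ be the subrepresentation it generates. Put $G_{n}=KZ$ for even $n$ and $G_{n}=N$ for odd $n$. Put $W_{-1}=0$ and $W_{0}=\sigma$, and let $W_{n+1}$ be the $G_{n+1}$-span of $W_{n}$. These spaces are finite-dimensional, and their union is $S$.

For $n\geq0$, let $\widetilde{W}_{n+1}$ be the quotient of $k[G_{n+1}]\otimes_{k[IZ]}W_{n}$ by the span of the elements $g\otimes w-1\otimes gw$ with $g\in G_{n+1}$ and $w\in W_{n-1}$. Thus a $G_{n+1}$-map out of $\widetilde{W}_{n+1}$ is the same as an $IZ$-map out of $W_{n}$ that is $G_{n+1}$-equivariant on $W_{n-1}$. Put
\[
R_{n+1}=\ker\big(\widetilde{W}_{n+1}\twoheadrightarrow W_{n+1}\big).
\]
The space $W_{n}$ embeds in $\widetilde{W}_{n+1}$ and meets $R_{n+1}$ trivially.

\begin{lemma}\label{cells}
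The kernel $J$ of $\ind_{KZ}^{G}\sigma\to S$ is the union of subrepresentations $0=J_{0}\subseteq J_{1}\subseteq\cdots$ with $J_{n}/J_{n-1}\cong\ind_{G_{n}}^{G}R_{n}$.
\end{lemma}
\begin{proof}
Let $A$ be a representation of $G_{n}$ that is an $IZ$-subrepresentation of a representation $B$ of $G_{n+1}$. Let $V(A,B)$ be the cokernel of
\[
\partial:\ind_{IZ}^{G}A\longrightarrow\ind_{G_{n}}^{G}A\oplus\ind_{G_{n+1}}^{G}B,\qquad ga\longmapsto(ga,-ga).
\]
This is the boundary map of a coefficient system on the tree of the amalgam, and the transition maps of that system are injective. Looking at an extremal edge in the support of a chain shows that $\partial$ is injective.

Put $V_{n}=V(W_{n-1},W_{n})$. A $G$-map out of $V_{n}$ is a $G_{n}$-map out of $W_{n}$ that is $G_{n-1}$-equivariant on $W_{n-1}$. The same description applies to $V(W_{n},\widetilde{W}_{n+1})$, which is therefore isomorphic to $V_{n}$. The snake lemma now gives exact sequences
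\[
0\longrightarrow\ind_{G_{n+1}}^{G}R_{n+1}\longrightarrow V_{n}\longrightarrow V_{n+1}\longrightarrow0.
\]
We have $V_{0}=\ind_{KZ}^{G}\sigma$. We also have $\varinjlim V_{n}=S$, since a map out of $S$ that commutes with $KZ$ and $N$ commutes with $G$. Take $J_{n}=\ker(V_{0}\to V_{n})$.
\end{proof}

Fix $0\neq v\in\sigma$. Every $z\in R_{n+1}$ can be written in $\widetilde{W}_{n+1}$ as a finite sum $\sum c\,g_{n+1}\otimes g_{n}\cdots g_{0}v$, with $c\in k$ and $g_{i}\in G_{i}$. Choose such an expression and put
\[
g_{z}=\sum c\,g_{n+1}g_{n}\cdots g_{0}\in k[G].
\]
Then $g_{z}v=0$ in $\Omega$. The following lemma changes the right-hand side of this relation.

\begin{lemma}\label{twist}
Let $\Omega$ be an envelope and let $n\geq1$. Let $\varphi:R'\to\Omega$ be a $G_{n+1}$-map defined on a subrepresentation $R'\subseteq R_{n+1}$.
\begin{enumerate}
\item The map $\varphi$ extends to a $G_{n+1}$-map $\widetilde{\varphi}:\widetilde{W}_{n+1}\to\Omega$ that vanishes on $W_{n-1}$. It can be chosen with values in any envelope $\Omega'\subseteq\Omega$ containing $\varphi(R')$.
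\item Let $\psi$ be a locally nilpotent $IZ$-endomorphism of $\Omega$ that agrees with $\widetilde{\varphi}$ on $W_{n}$ and vanishes on $\varphi(R')$. Keep the action of $G_{n}$, and let $g\in G_{n+1}$ act by $(1+\psi)^{-1}g(1+\psi)$. This defines a twist of $\Omega$ that is injective for $KZ$ and for $N$. In this twist, the action of $KZ$ on $\sigma$ is unchanged, and $g_{z}v=\varphi(z)$ for all $z\in R'$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), extend $\varphi$ by zero to $R'\oplus W_{n-1}$ and use injectivity.

In (2), the two actions agree on $IZ$, so they define a twist. Each of them is isomorphic to the old one, hence injective. As $\psi$ vanishes on the $G_{n+1}$-stable space $W_{n-1}$, the action of $G_{n+1}$ on this space is unchanged. So the action on $\sigma$ and the vectors $w=g_{n}\cdots g_{0}v\in W_{n}$ are unchanged. In terms of the old action, the new value of $g_{z}v$ is
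\[
(1+\psi)^{-1}\sum c\,g_{n+1}\big(w+\widetilde{\varphi}(w)\big)=(1+\psi)^{-1}\big(0+\widetilde{\varphi}(z)\big)=\varphi(z).\qedhere
\]
\end{proof}

Together with the links of Section 1, this lets us attach generators of any type to an envelope.

\begin{proposition}\label{generator}
Let $F\neq\Qp$ and $k=\Fp$. Let $\Omega$ be an envelope, let $\tau\subseteq\Omega$ be a weight of dimension greater than one, and let $\rho$ be an irreducible representation of $KZ$ or of $N$. Then there is an envelope $\Omega^{+}\supseteq\Omega$ with a copy of $\rho$ that generates a subrepresentation containing $\tau$.
\end{proposition}
\begin{proof}
Write $\tau\cong\sigma_{\chi'}$. By Lemma \ref{types} (2), we may assume that $\rho$ is a weight $\sigma=\sigma_{\chi}$. By Theorem \ref{connected} and induction on the length of the chain, we may assume that $\chi\to\chi'$.

Apply Lemma \ref{cells} to $\sigma\subseteq\Omega_{\sigma}$, so that $S=\pi_{\sigma}$. The map $\widetilde{W}_{1}=\sigma\oplus\Pi\sigma\to\Omega_{\sigma}$ is injective on $I(1)$-invariants. Hence $R_{1}=0$, $V_{1}=\ind_{KZ}^{G}\sigma$ and $J_{2}=\ind_{KZ}^{G}R_{2}$. By \eqref{T}, the subspace $T\sigma$ of $V_{1}$ lies in the image of $\widetilde{W}_{2}$. It maps to zero in $S$, so it lies in $R_{2}$. The kernel $\overline{J}$ of $\pi(\sigma,0,1)\to S$ therefore has an exhaustive filtration with graded pieces $\ind_{KZ}^{G}(R_{2}/T\sigma)$ and $\ind_{G_{n}}^{G}R_{n}$ for $n\geq3$.

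Since $S$ is admissible, Lemma \ref{X} (1) and (2) give $\chi'\in\XX(\overline{J})$. A vector witnessing this lies in a finite step of the filtration. We refine the filtration by composition series of the $R_{n}$ and apply Lemma \ref{X} (1) and (3). This yields $n\geq1$ and an irreducible subquotient $R'/R''$ of $R_{n+1}$ of type $\chi'$. By Lemma \ref{types} (2), there is a map $\varphi:R'\to R'/R''\hookrightarrow\Omega$ whose image generates the same subrepresentation as $\tau$.

Now apply Lemma \ref{twist} to $\Omega_{\sigma}\oplus\Omega$. Choose $\widetilde{\varphi}$ with values in $\Omega$. Extend $\widetilde{\varphi}|_{W_{n}}$ to an $IZ$-map $\Omega_{\sigma}\to\Omega$, and then by zero on $\Omega$. The resulting $\psi$ has square zero. The corresponding twist $\Omega^{+}$ is an extension of $\Omega_{\sigma}$ by $\Omega$, so it is an envelope. In it, the subrepresentation generated by $\sigma$ contains $\varphi(R')$, and hence $\tau$.
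\end{proof}

\section{Supersingular representations}

The following theorem supplies infinitely many relations. It is due to Hu in characteristic $p$ \cite[Corollaire 1.4]{hu12}, to Schraen for quadratic extensions of $\Qp$ \cite{schr15}, and to Wu for all finite extensions other than $\Qp$ \cite{wu21}.

\begin{theorem}\label{notfp}
Let $F\neq\Qp$, and let $\pi$ be an irreducible supersingular representation of $G$ over $\Fp$ with a central character. Then $\pi$ is not of finite presentation: the kernel of a surjection $\ind_{KZ}^{G}\sigma\to\pi$, with $\sigma$ a weight, is not finitely generated.
\end{theorem}

\begin{proposition}\label{deep}
Let $F\neq\Qp$, let $\Omega$ be an envelope over $k$, and let $\ell\geq1$. Let $v\neq0$ be a vector of a weight $\sigma\subseteq\Omega$ that generates a subrepresentation $S$ with $S\otimes_{k}\Fp$ irreducible. Then there are an irreducible representation $\rho$ of $KZ$ or of $N$, a non-zero $z\in\rho$, and $g\in k[G]$ with the following property. For every finite extension $k'/k$ and every equivariant map $\varphi:\rho\otimes k'\to\Omega\otimes k'$, there is a twist of $\Omega\otimes k'$ that is an envelope, agrees with $\Omega\otimes k'$ to level $\ell$, and satisfies $gv=\varphi(z)$.
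\end{proposition}
\begin{proof}
The representation $S\otimes\Fp$ is supersingular. By Lemma \ref{cells} and Theorem \ref{notfp}, infinitely many $R_{n}$ are non-zero. Put $B=\Omega^{K(\ell+1)}$, which is finite-dimensional. Choose $n\geq1$ with $R_{n+1}\neq0$ and $B\cap S\subseteq W_{n-1}$. Let $\rho$ be an irreducible subrepresentation of $R_{n+1}$, let $0\neq z\in\rho$, and put $g=g_{z}$.

Extend scalars to $k'$, and choose $\widetilde{\varphi}$ as in Lemma \ref{twist} (1). It vanishes on $W_{n}\cap B$. So $\widetilde{\varphi}|_{W_{n}}$ extends by zero to $W_{n}+B$, and then to an $IZ$-endomorphism $\psi$ of $\Omega$. This endomorphism kills the socle $\Omega^{I(1)}$, so it is locally nilpotent. It also kills $\varphi(\rho)\subseteq\Omega^{K(1)}$. Thus Lemma \ref{twist} (2) applies. The twist agrees with $\Omega$ to level $\ell$, because $KZ\cup N$ maps $\Omega^{K(\ell)}$ into $B$. In particular, it is $T$-nilpotent.
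\end{proof}

For a representation $\pi$ of $G$ and $n\geq1$, the \emph{diagram of level} $n$ is
\[
D^{(n)}(\pi)=\big(\pi^{K(n)},\ \pi^{K(n)}\cap\Pi\pi^{K(n)},\ \mathrm{can}\big).
\]
An embedding $D^{(n)}(\pi)\hookrightarrow D^{(n)}(\pi')$ is a $KZ$-equivariant injection $\pi^{K(n)}\to\pi'$ that commutes with $\Pi$ on the second term. These diagrams exhaust $\pi$ as $n$ grows, and they are finite-dimensional if $\pi$ is admissible.

\begin{proposition}\label{merge}
Let $F\neq\Qp$, let $\pi$ be a finite direct sum of irreducible admissible supersingular representations, and let $n\geq1$. Then $D^{(n)}(\pi)$ embeds in $D^{(n)}(\pi')$ for some irreducible admissible supersingular $\pi'$ whose $K$-socle contains every weight with central character $\zeta$.
\end{proposition}
\begin{proof}
After adding the summands $\pi_{\sigma}$ of Corollary \ref{envelopes}, we may assume that $\pi$ contains every weight. By Lemma \ref{types} (1), each irreducible summand of $\pi$ contains a weight of dimension greater than one. Choose such a weight in the $j$-th summand, and a non-zero vector $v_{j}$ in it.

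Embed $\pi$ in an envelope and apply Proposition \ref{generator} finitely many times. We obtain an envelope $\Omega_{0}\supseteq\pi$ with embeddings $\varphi_{\rho,j}:\rho\to\Omega_{0}$, one for each $j$ and each irreducible representation $\rho$ of $KZ$ or of $N$, such that $v_{j}\in\Fp[G]\varphi_{\rho,j}(\rho)$. We also have $\pi^{K(n)}\subseteq\sum_{j}\Fp[G]v_{j}$. Choose $\ell_{0}\geq n$ such that these inclusions hold in every twist that agrees with $\Omega_{0}$ to level $\ell_{0}$.

The pairs $(w,j)$ with $0\neq w\in\soc_{K}\Omega_{0}$ form a countable set, because $\Fp$ is countable. Enumerate them. Suppose that the envelope $\Omega_{m-1}$ and the integer $\ell_{m-1}$ have been constructed, and let $(w,j)$ be the $m$-th pair. The subrepresentation of $\Omega_{m-1}$ generated by $w$ is admissible, so it has an irreducible subrepresentation. Choose a weight in the latter, and a non-zero vector $v$ in this weight. Choose $\ell\geq\ell_{m-1}$ such that the inclusion $v\in\Fp[G]w$ persists in all twists agreeing with $\Omega_{m-1}$ to level $\ell$. Apply Proposition \ref{deep}, and for the $\rho$ that it provides, take $\varphi=\varphi_{\rho,j}$. This gives an envelope $\Omega_{m}$ in which $\Fp[G]w$ contains $\varphi_{\rho,j}(z)$. It therefore contains $\varphi_{\rho,j}(\rho)$ and $v_{j}$. Choose $\ell_{m}>\ell$ such that the inclusion $v_{j}\in\Fp[G]w$ persists to level $\ell_{m}$.

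The limit twist is $T$-nilpotent and has the same $K$-socle as $\Omega_{0}$. In it, every non-zero subrepresentation meets the $K$-socle, and hence contains all the $v_{j}$. So the subrepresentation $\pi'$ generated by the $v_{j}$ is irreducible, admissible and supersingular. It contains $\pi^{K(n)}$, on which the elements of $KZ\cup N$ act as they do in $\pi$.
\end{proof}

\begin{theorem}\label{main}
Let $F\neq\Qp$ be a non-archimedean local field, and let $n\geq1$. Let $\pi$ be a finite direct sum of irreducible admissible supersingular representations of $G$ with central character $\zeta$. Then there are a finite field $k\subset\Fp$ and irreducible admissible supersingular representations $\pi_{\lambda}$, indexed by all sequences $\lambda=(\lambda_{1},\lambda_{2},\ldots)$ in $\Fp$, with the following properties.
\begin{enumerate}
\item $D^{(n)}(\pi)$ embeds in $D^{(n)}(\pi_{\lambda})$.
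\item The $K$-socle of $\pi_{\lambda}$ is independent of $\lambda$ and contains every weight with central character $\zeta$. If $\pi$ is irreducible and already contains all these weights, then $\soc_{K}\pi_{\lambda}=\soc_{K}\pi$.
\item The $\pi_{\lambda}$ are pairwise non-isomorphic.
\item $\pi_{\lambda}$ has a model over $k(\lambda)=k(\lambda_{1},\lambda_{2},\ldots)$. If this field is infinite, then $\pi_{\lambda}$ has no model over a finite field.
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition \ref{merge}, we may assume that $\pi$ is irreducible and contains every weight. Let $\Omega\supseteq\pi$ be an envelope with the same $K$-socle. Put $D=\pi^{K(n)}$, and fix a non-zero vector $v$ in a weight $\sigma\subseteq D$. By Lemma \ref{types} (2), every irreducible representation of $KZ$ or of $N$ embeds in $D$.

As $\pi$ is irreducible and admissible, its endomorphisms are scalars. The Jacobson density theorem then gives $e_{1},\ldots,e_{t}\in\Fp[G]$ that preserve $D$ and induce a basis of $\mathrm{End}_{\Fp}(D)$. Choose $\ell_{0}\geq n$ such that the $e_{i}$ act on $D$ in the same way in every twist that agrees with $\Omega$ to level $\ell_{0}$. In such a twist, a non-zero subrepresentation meets $\soc_{K}\Omega\subseteq D$, and so it contains $D$. Hence $v$ generates an irreducible admissible supersingular representation, which contains $D^{(n)}(\pi)$ and has the same $K$-socle as $\pi$.

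We first descend to a finite field. As a representation of $KZ$, the injective hull $\Omega$ has a model over $\Fq$. Put $A=\Omega^{K(\ell_{0})}+\Pi\Omega^{K(\ell_{0})}$. This is a finite-dimensional representation of $N$ containing $\Omega^{I(1)}$. Choose a finite field $k\supseteq\Fq$ over which $A$, the action of $\Pi$ on $A$, and $D$, $\sigma$, $v$, $e_{1},\ldots,e_{t}$ are all defined. The freeness in Lemma \ref{types} (1) descends to $k$. So Lemma \ref{extend} gives an envelope $\Omega_{0}$ over $k$ such that $\Omega_{0}\otimes\Fp$ is a twist of $\Omega$ agreeing with it to level $\ell_{0}$.

Put $k_{m}=k(\lambda_{1},\ldots,\lambda_{m})$. We construct envelopes $\Omega_{m}$ over $k_{m}$ and integers $\ell_{m}$ that depend only on $\lambda_{1},\ldots,\lambda_{m}$. Suppose that $\Omega_{m-1}$ and $\ell_{m-1}$ are given. By the second paragraph, Proposition \ref{deep} applies to $\Omega_{m-1}$, $\ell_{m-1}$ and $v$. Let $\rho$, $z$ and $g$ be as in that proposition. Choose an embedding $\varphi:\rho\to D$ defined over $k_{m-1}$, and a $k_{m-1}$-linear combination $e$ of the $e_{i}$ with $e\varphi(z)=v$. Put $g_{m}=eg\in k_{m-1}[G]$. This element depends only on $\lambda_{1},\ldots,\lambda_{m-1}$. Applying the proposition to the map $\lambda_{m}\varphi$, we get an envelope $\Omega_{m}$ over $k_{m}$ that agrees with $\Omega_{m-1}\otimes k_{m}$ to level $\ell_{m-1}$, and in which
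\begin{equation}\label{parameter}
g_{m}v=\lambda_{m}v.
\end{equation}
Choose $\ell_{m}>\ell_{m-1}$ such that \eqref{parameter} persists to level $\ell_{m}$.

The limit of the $\Omega_{m}\otimes\Fp$ is a twist of $\Omega$ defined over $k(\lambda)$, and it agrees with $\Omega$ to level $\ell_{0}$. Let $\pi_{\lambda}$ be its subrepresentation generated by $v$. Then $\pi_{\lambda}$ is irreducible, admissible and supersingular. It satisfies (1), (2) and the first part of (4), and \eqref{parameter} holds in it for every $m$.

Let $\theta:\pi_{\lambda}\to\pi_{\lambda'}$ be an isomorphism. Then $\theta(v)$ lies in the $K$-socle, hence in $D$. Let $e$ be a combination of the $e_{i}$ that projects $D$ onto the line spanned by $v$. Then $\theta(v)=\theta(ev)=e\theta(v)$ is a non-zero multiple of $v$. If $\lambda$ and $\lambda'$ have the same first $m-1$ terms, they give the same $g_{m}$, and so \eqref{parameter} forces $\lambda_{m}=\lambda'_{m}$. Thus $\lambda=\lambda'$, which proves (3).

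Finally, suppose that $\pi_{\lambda}$ has a model over a finite field $k'$. After enlarging $k'$, we may assume that $k'\supseteq k$ and that $v$ belongs to the model. If $\lambda_{1},\ldots,\lambda_{m-1}\in k'$, then $g_{m}\in k'[G]$, and \eqref{parameter} gives $\lambda_{m}\in k'$. By induction $k(\lambda)\subseteq k'$, which completes the proof of (4).
\end{proof}

\begin{corollary}\label{count}
Let $\sigma$ be any weight, and let $\eta$ be any smooth character of $F^{\times}$. The number of isomorphism classes of irreducible admissible quotients of $\pi(\sigma,0,\eta)$ is $1$ if $F=\Qp$, and $2^{\aleph_{0}}$ otherwise. If $F\neq\Qp$, then $2^{\aleph_{0}}$ of these quotients for $\eta=1$ have a model over one and the same finite field, and $2^{\aleph_{0}}$ of them have no model over a finite field.
\end{corollary}
\begin{proof}
The case $F=\Qp$ is \cite[Th\'eor\`eme 1.1]{bre03}. Let $F\neq\Qp$. After twisting, we may assume that $\eta=1$. Take for $\zeta$ the central character of $\sigma$, and apply Theorem \ref{main} to $\pi_{\sigma}$. The operator $T$ is nilpotent on the non-zero space $\Hom_{K}(\sigma,\pi_{\lambda})$, so each $\pi_{\lambda}$ is a quotient of $\pi(\sigma,0,1)$. There are $2^{\aleph_{0}}$ sequences with $k(\lambda)=k$, and $2^{\aleph_{0}}$ sequences with $k(\lambda)$ infinite. For the upper bound, note that $\pi(\sigma,0,1)$ is a countable set, so it has at most $2^{\aleph_{0}}$ subrepresentations.
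\end{proof}

\begin{corollary}\label{nonadm}
If $F\neq\Qp$, then every $\pi(\sigma,0,\eta)$ has a non-admissible irreducible quotient.
\end{corollary}
\begin{proof}
We may again assume that $\eta=1$. Put $\pi_{1}=\pi_{\sigma}$ and $n_{1}=1$. Given $\pi_{m}$ and $n_{m}$, use Proposition \ref{merge} to embed $D^{(n_{m})}(\pi_{m}\oplus\pi_{m})$ in $D^{(n_{m})}(\pi_{m+1})$, with $\pi_{m+1}$ irreducible, admissible and supersingular. Regard $E_{m}=\pi_{m}^{K(n_{m})}$ as a subspace of $\pi_{m+1}$ through the first summand. By the density theorem, finitely many elements of $\Fp[G]$ preserve $E_{m}$ and induce a basis of $\mathrm{End}_{\Fp}(E_{m})$. Write them in terms of $KZ\cup N$. Choose $n_{m+1}>n_{m}$ such that $E_{m}$, and all the intermediate vectors that occur when these elements are applied to $E_{m}$, lie in the second term of $D^{(n_{m+1})}(\pi_{m+1})$.

The union $E$ of the $E_{m}$ carries compatible smooth actions of $KZ$ and $N$, and hence an action of $G$. The subrepresentation generated by a non-zero vector of $E_{m}$ contains $E_{m}$, so $E$ is irreducible. It contains a copy of $\sigma$ killed by $T$, so it is a quotient of $\pi(\sigma,0,1)$. It is not admissible, because $\dim E_{m+1}^{I(1)}\geq2\dim E_{m}^{I(1)}$.
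\end{proof}

\begin{remark}
In general, the representations $\pi_{\lambda}$ have a larger $K$-socle than $\pi$. The reason is that we do not control the type of the representation $\rho$ in Proposition \ref{deep}. We have not proved that the socle of an arbitrary irreducible $\pi$ can be kept fixed. Theorem \ref{main} (2) gives this when $\pi$ contains every weight with central character $\zeta$. By Lemma \ref{types}, that condition always holds if $q=2$.
\end{remark}

\end{document}
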